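# The volume conjecture for all hyperbolic two-bridge knots and links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kashaev's volume conjecture, with a complete asymptotic expansion, for every hyperbolic two-bridge knot and link. For knots we also prove the complexified conjecture. The main tool is a general saddle-point theorem for state sums, which replaces explicit contour deformations by a volume inequality.

## 1. Introduction

Let $q=e^{2\pi i/N}$. Let $J_N(K)$ be the colored Jones polynomial of a link $K$ for the $N$-dimensional representation, normalized to be $1$ on the unknot and evaluated at $q$. This is the Kashaev invariant [MM]. For hyperbolic $K$, the volume conjecture [Ka] says that $\frac{2\pi}{N}\log|J_N(K)|\to\operatorname{Vol}(K)$. Its complexification [MMOTY] says that the phase gives the Chern–Simons invariant $\operatorname{CS}(K)\in\mathbb R/\pi^2\mathbb Z$.

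**Previous results.** The conjecture is known for hyperbolic knots with at most seven crossings [AH, O1, OY, O2], for some eight-crossing knots (a preprint of Takata), and for sufficiently twisted twist knots [CZ]. It is also known for special links such as twisted Whitehead links and Whitehead chains [Zh, Ve].

The largest previous family of hyperbolic knots that I know of is due to J. Murakami [Mu]. He treats the double twist knots, which are the two-bridge knots with two twist regions. His argument assumes that $N$ is odd, and its contour deformations rely on numerical plots. All these knots have bounded volume. The recent papers [Sh, MWYY] concern a different conjecture, that of Chen and Yang, for long Dehn fillings.

**New result.** Write $f_N\doteq g_N$ if $f_N=c_Ng_N$, where $c_N$ has an asymptotic expansion $\kappa_0+\kappa_1N^{-1}+\kappa_2N^{-2}+\cdots$ with $\kappa_0\ne0$.

**Theorem 1.** *For every hyperbolic two-bridge knot or link $K$ there is $\varsigma\in\mathbb C$ such that, as $N\to\infty$ through all integers,*
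$$J_N(K)\doteq N^{3/2}e^{N\varsigma},\qquad 2\pi\operatorname{Re}\varsigma=\operatorname{Vol}(K).$$
*If $K$ is a knot, then $2\pi\varsigma\equiv\operatorname{Vol}(K)+i\operatorname{CS}(K)\pmod{i\pi^2}$.*

There is no restriction on the number or the lengths of the twist regions, and the volumes that occur are unbounded. Together with the torus knot case [KT], this proves the volume conjecture for all two-bridge knots. For two-component links we compute $\varsigma$ but do not identify its imaginary part with $\operatorname{CS}$. Conventions in the literature differ by a global mirror image; we fix the sign of $\operatorname{CS}$ so that the complexified conjecture holds for $5_2$.

**Method.** We use Poisson summation as Ohtsuki does [O1]. We then move all the contours by one descending flow, in the spirit of Picard–Lefschetz theory [Wi] and of Palais–Smale arguments. The flow crosses the branch cuts of the dilogarithm, a phenomenon studied for particular state integrals in [FW]. We record the resulting corrections in a twisted de Rham differential. The geometric saddle is then counted exactly once, by the convexity coming from angle structures (compare [BGP]).

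## 2. The quantum dilogarithm

Throughout, $x=u+iy$, $z=e^{2\pi ix}$, $\tilde z=e^{2\pi iNx}$ and $q^a=e^{2\pi ia/N}$. We write $D$ for the Bloch–Wigner function, and $(t;q)_l=\prod_{k=0}^{l-1}(1-q^kt)$, $(q)_l=(q;q)_l$.

Let $\Sigma=\{0\le u\le1\}$. Put $\mathcal L(x)=\operatorname{Li}_2(z)/2\pi i$, using the principal branch in the interior of $\Sigma$ and extending continuously to $\Sigma$. Faddeev's function is $\Phi=e^\varphi$, where
$$\varphi(x)=\int_{-\infty}^{\infty}\frac{e^{(2x-1)t}\,dt}{4t\sinh t\,\sinh(t/N)}$$
and the contour passes above $0$. The function $\Phi$ is holomorphic and nonzero near $\Sigma$. It continues meromorphically, with all zeros and poles in $(\mathbb Z+\frac12)/N$.

The following standard identities come from the residue theorem (see [O1]):
$$\Phi(x+\tfrac1{2N})=\frac{\Phi(x-\frac1{2N})}{1-z},\qquad \Phi(x+1)=\frac{\Phi(x)}{1+\tilde z},\tag{1}$$
$$\overline{\Phi(x)}=q^{-1/24}e^{\pi iN(x^2-x+1/6)}\Phi(x)\qquad(x\in[0,1]),\tag{2}$$
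$$\frac1{(q)_l}=\frac{\Phi(\frac{2l+1}{2N})}{\Phi(\frac1{2N})},\qquad \Phi(\tfrac1{2N})=\sqrt N\,e^{\pi i/4-\pi iN/12}q^{-1/24}.\tag{3}$$
By dominated convergence, $\varphi/N\to\mathcal L$ locally uniformly on the closed strip $\Sigma$. On compact subsets of its interior, $\varphi-N\mathcal L$ has an asymptotic expansion in odd powers of $1/N$.

## 3. A saddle-point theorem for state sums

Let $Q(x)=\pi i\,x^TBx+i\,b\cdot x+ib_0$ on $\mathbb C^n$, with $B$ a symmetric integer matrix and $b,b_0$ real. Fix integers $d_j\ge1$, numbers $\sigma_j\in(0,1)$ and an entire function $a$. Put $\Lambda_\sigma=\{(k+\sigma)/N:0\le k<N\}$ and
$$F(x)=a(x)e^{NQ(x)}\prod_j\Phi(x_j)^{d_j},\qquad S_N=\sum_{x\in\Lambda_{\sigma_1}\times\dots\times\Lambda_{\sigma_n}}F(x).$$
Define
$$V=Q+\sum_j d_j\mathcal L(x_j),\qquad G_j=e^{\partial_jV}=\frac{e^{ib_j}\prod_kz_k^{B_{jk}}}{(1-z_j)^{d_j}},\qquad \mathcal D=\frac1{2\pi}\sum_j d_jD(z_j).$$
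Direct computation gives
$$\operatorname{Re}V=\mathcal D-y\cdot\operatorname{Im}\nabla V,\qquad \operatorname{Re}\operatorname{Hess}V=\operatorname{diag}\Big(-\frac{2\pi d_j\operatorname{Im}z_j}{|1-z_j|^2}\Big).\tag{4}$$

**Theorem 2.** *Suppose that $0<\operatorname{Re}x_j^0<\frac12$ and $G_j(z^0)=1$ for all $j$, and that $a(x^0)\neq0$. Put $v=\mathcal D(z^0)>0$. Assume:*

**(H)** *Every sequence in $(\mathbb C^*)^n$ with $\min(|z_j-1|,|G_j-1|)\to0$ for each $j$, and with $\liminf\mathcal D\ge v$, converges to $z^0$.*

*Then $S_N\doteq N^{n/2}e^{N\varsigma_0}$, where $\varsigma_0=V(x^0)-x^0\cdot\nabla V(x^0)$ has real part $v$.*

For $m\in\mathbb Z^n$ put $F_m=Fe^{2\pi iNm\cdot x}$. Define $m^0\in\mathbb Z^n$ by $\nabla V(x^0)=-2\pi im^0$. Write $\langle x\rangle=\operatorname{dist}(x,\mathbb Z)$.

By (4) the Hessian at $x^0$ is nondegenerate. So $z^0$ has a compact neighbourhood $Z\subset\{\operatorname{Im}z_j>0\ \forall j\}$ containing no other solution of $G_1=\dots=G_n=1$. By (H), there is $\varepsilon_0\in(0,\min_j u_j^0)$ with the following property.

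$(*)$ *If $\mathcal D\ge v-2\varepsilon_0$, and for each $j$ either $\langle x_j\rangle\le2\varepsilon_0$ or $|G_j-1|\le\varepsilon_0$, then $z\in Z$ and $\langle x_j\rangle>2\varepsilon_0$ for all $j$.*

A *face* is obtained by choosing a nonempty proper subset of the variables, setting each of them to $0$ or $1$ in $Q$, and deleting their factors $\Phi$. This gives data of the same kind in fewer variables. Its functions $G_j$ and $\mathcal D$ are the original ones with the chosen $z$'s equal to $1$. Hence no point of a face satisfies the hypothesis of $(*)$.

**Proposition 3.** *Fix $m$ and $0<\delta<\varepsilon_0$. Let $C$ be the cube with sides $[\delta,1-\delta]$.*

*(a) If $m=m^0$, then $\int_CF_m\,dx\doteq N^{-n/2}e^{N\varsigma_0}$. Otherwise the integral is $O(e^{N(v-\varepsilon)})$ for some $\varepsilon>0$.*

*(b) For a face, there are $\varepsilon>0$ and a compact set $E$ such that $|\int_CF_m\,dx|\le\mathrm{const}\cdot e^{N(v-\varepsilon)}\sup_E|a|$ for all $N$ and all entire functions $a$.*

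*Proof.* We prove both parts together. For a face, ignore the points $p_k$ and the tubes below, and take $U_0=U_1=\emptyset$ and $c=v-\varepsilon_0$.

**Step 1: a covering space.** Let
$$X=\{(x,\ell)\in(\mathbb C\setminus\mathbb Z)^n\times\mathbb C^n: e^{\ell_j}=G_j\ \forall j\},\qquad h=\mathcal D-y\cdot\operatorname{Im}\ell.$$
The deck transformation $T_j$ adds $2\pi i$ to $\ell_j$, so $h\circ T_j=h-2\pi y_j$.

For $k\in\mathbb Z^n$, the sheets of $X$ over the interior of $k+\Sigma^n$ are indexed by $m'\in\mathbb Z^n$. The sheet $(k,m')$ is given by $\ell=\nabla V_{k,m'}$, where
$$V_{k,m'}=Q+\sum_j d_j\mathcal L(x_j-k_j)+2\pi im'\cdot x.$$
As in (4), $h=\operatorname{Re}V_{k,m'}$ on this sheet. Thus $dh=\operatorname{Re}\sum\ell_jdx_j$ on $X$.

Lift $C$ to the sheet $(0,m)$, and put $p_k=(x^0+k,0)$. The translations $x\mapsto x+k$, with $\ell$ fixed, preserve $X$ and $h$ and permute the points $p_k$.

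**Step 2: a twisted closed form.** On the sheet $(k,m')$ put
$$F_{k,m'}=a\,e^{NQ+2\pi iNm'\cdot x}\prod_j\Phi(x_j-k_j)^{d_j}.$$
Let $s_j=\operatorname{sign}y_j$. On the imaginary axis, $\mathcal L(x+1)-\mathcal L(x)$ equals $0$ for $y>0$ and $-2\pi ix$ for $y<0$. Together with (1), this shows that two sheets meeting along a wall $u_j\in\mathbb Z$ satisfy
$$F_{\rm left}=(1+\tilde z_j^{\,s_j})^{-d_j}F_{\rm right}.$$

Choose a smooth function $\rho_0$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty]$. For $0<u<1$ put $\rho(x)=\rho_0(u/\varepsilon_0+u/|y|)$. Then
$$\hat F=F_{k,m'}\prod_j(1+\tilde z_j^{\,s_j})^{-d_j\rho(x_j-k_j)}$$
is a smooth function on all of $X$, and it equals $F_m$ on $C$. Over a compact subset of the base, uniformly in the sheet,
$$|\hat F|\le|a|\,e^{N(h+o(1))}.\tag{5}$$

The forms $d\rho(x_j-k_j)$ glue to a smooth closed $1$-form $\omega_j$, independent of $N$, whose support misses $\{y_j=0\}$. Put $\beta=\hat F\,dx_1\wedge\dots\wedge dx_n$. Since $T_j^*\hat F=\tilde z_j\hat F$, expanding $\log(1+\tilde z_j^{\,s_j})$ gives
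$$d\beta=W\beta,\qquad\text{where}\quad W\gamma=\sum_jd_j\,\omega_j\wedge\sum_{l\ge1}\frac{(-1)^l}{l}(T_j^{\,ls_j})^*\gamma.\tag{6}$$
Call the move from a point of $\operatorname{supp}\omega_j$ to its image under $T_j^{\,ls_j}$ a *jump*. A jump lowers $h$ by $2\pi l|y_j|$.

**Step 3: a descending flow.** Choose a smooth periodic function $\kappa\ge0$, equal to $0$ where $\langle x\rangle\le\varepsilon_0$ and to $1$ where $\langle x\rangle\ge2\varepsilon_0$. Define a vector field $\xi$ on $X$ by
$$\dot x_j=-\frac{\kappa(x_j)\,\bar\ell_j}{\sqrt{1+|\ell_j|^2}}-i\,y_j\arctan(h-\mathcal D).$$
We have $|\dot x_j|\le\mathrm{const}\cdot\langle x_j\rangle$, uniformly in the sheet. So the flow $\phi_t$ is complete, and in bounded time it moves the base point only within a compact subset of $(\mathbb C\setminus\mathbb Z)^n$. It preserves the hypersurfaces $x_j=\delta$ and $x_j=1-\delta$. Moreover
$$\xi h=-\sum_j\frac{\kappa(x_j)|\ell_j|^2}{\sqrt{1+|\ell_j|^2}}-(h-\mathcal D)\arctan(h-\mathcal D)\le0.$$

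Suppose that $\xi h\to0$ along a sequence in $\{h\ge v-\varepsilon_0\}$. Then $h-\mathcal D\to0$, and the hypothesis of $(*)$ eventually holds. Hence $\ell\to0$ and $z\to z^0$. It follows that, on $\{h\ge v-\varepsilon_0\}$, the function $\xi h$ is bounded away from $0$ outside any translation-invariant neighbourhood of the points $p_k$.

Let $O$ be a small open ball about $u^0$ with closure in $(\varepsilon_0,\frac12)^n$. Let the *tube* $\mathcal T_k$ be the sheet through $p_k$ over $k+O+i\mathbb R^n$. The tubes miss the supports of the $\omega_j$.

By (4), $h$ is strictly concave in $u$ and strictly convex in $y$ on $\mathcal T_0$. For small $O$, the implicit function theorem shows that $h(u,\cdot)$ attains its minimum $\bar h(u)$ at a point $y(u)$ depending smoothly on $u\in O$. The function $\bar h$ is concave, and
$$\bar h(u)\le h(u,y^0)\le v-\mathrm{const}\cdot|u-u^0|^2.\tag{7}$$

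Choose $\psi\in C_c^\infty(O)$ equal to $1$ near $u^0$. Let $\psi_k$ be $\psi(u-k)$ on $\mathcal T_k$ and zero elsewhere. Let $U_1$ be the union of the balls of radius $2r_0$ about the $p_k$, where $r_0$ is so small that $\sum\psi_k=1$ and $h\ge v-\varepsilon_0$ on $U_1$.

A flow line going from radius $r_0$ to radius $2r_0$ loses height at least $2\nu$, for some $\nu\in(0,\varepsilon_0)$. Put $c=v-\nu$. Decrease $\nu$ so that the convex set $O_c=\{\bar h>c\}$ is relatively compact in $O$. Let $U_0$ be a union of equal balls about the $p_k$, of radius at most $r_0$, on which $h<v+\nu$. Then:

- a flow line that starts in $U_0$ and leaves $U_1$ falls below height $c$;
- there is $\mu>0$ with $\xi h\le-\mu$ on $\{h\ge c\}\setminus U_0$.

**Step 4: pushing the integral down.** Let $\mathcal A$ be the space of smooth forms on $X$ that are supported in $\{h>c\}$ and pull back to zero on all the hypersurfaces $x_j=\delta$ and $x_j=1-\delta$.

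On $\mathcal A$ the sum defining $W$ is locally finite, and $W$ preserves $\mathcal A$. The $\omega_j$ are closed and deck-invariant, and the $T_j$ commute. So $d_W=d-W$ satisfies $d_W^2=0$. The $\omega_j$ vanish near $C$, so Stokes' theorem gives $\int_Cd_W\gamma=0$ for $\gamma\in\mathcal A$.

Choose $\tau>0$ with $\mu\tau>\max_Ch-c$. Consider paths from $C$ consisting of jumps and of flow segments of total duration at most $\tau$. Their base points stay in a fixed compact set. On the part of this set in $\operatorname{supp}\omega_j$, the number $|y_j|$ is bounded below. So every jump on such a path lowers $h$ by at least some $g>0$.

Choose an integer $M$ so large that $t=\tau/M$ satisfies $\mu t\le g$. Define operators on $\mathcal A$ by
$$H=\int_0^t\phi_s^*\,\iota_\xi\,ds,\qquad P=1+d_WH+Hd_W=\phi_t^*-WH-HW.$$
The last equality is Cartan's formula. Put $\lambda(\gamma)=\int_CP^M\gamma$. This functional is independent of $N$ and $a$. Let $\|\cdot\|$ denote the supremum norm on a sufficiently large compact subset of $X$. For forms in $\mathcal A$ of the appropriate degree:

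1. $\lambda(d_W\gamma)=0$.
2. $|\lambda(\gamma)|\le\mathrm{const}\,\|\gamma\|$ and $|\lambda(\gamma)-\int_C\gamma|\le\mathrm{const}\,\|d_W\gamma\|$.
3. $\lambda(\gamma)=0$ if $\gamma$ vanishes on $U_1$.

Property 1 holds because $P$ commutes with $d_W$. For the same reason,
$$\lambda(\gamma)-\int_C\gamma=\sum_{l<M}\int_CP^lHd_W\gamma.$$
Neither $H$ nor the last expression for $P$ differentiates its argument, and only boundedly many jumps land above height $c$. This gives property 2.

For property 3, note that $P^M\gamma$ on $C$ depends only on the values of $\gamma$ at the ends of paths with $M$ steps. Each step is either the flow for time $t$, or a jump combined with the flow for time at most $t$. If a path avoided $U_0$ and stayed above height $c$, it would lose at least $\mu t$ per step, hence $\mu\tau$ in total, which is impossible. A path that meets $U_0$ either stays in $U_1$ or falls below $c$, because no jump starts in $U_1$. So every path ends in $U_1\cup\{h\le c\}$, where $\gamma$ vanishes.

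Now fix $c<c_1<c_2<v$ and a smooth function $\chi$ equal to $0$ below $c_1$ and to $1$ above $c_2$. Then $\beta'=\chi(h)\beta$ lies in $\mathcal A$. By (6), $d_W\beta'=-d_W\big((1-\chi(h))\beta\big)$, and this involves only values of $\beta$ at heights at most $c_2$. By (5), summing a geometric series, there are $\varepsilon>0$ and a compact set $E$ with
$$\|d_W\beta'\|+\Big|\int_C(\beta-\beta')\Big|\le\mathrm{const}\cdot e^{N(v-\varepsilon)}\sup_E|a|.\tag{8}$$
For a face, $\lambda=0$ by property 3. So property 2 and (8) prove (b).

**Step 5: the critical points.** By property 3, $\lambda(\beta')=\sum_k\lambda(\psi_k\beta')$, and the sum is finite. If $\gamma$ is an $(n-1)$-form on $\mathcal T_k$ supported in $\{h>c\}$, then properties 1 and 3 give
$$\lambda(\psi_k\,d\gamma)=\lambda(d_W(\psi_k\gamma))-\lambda(d\psi_k\wedge\gamma)=0.\tag{9}$$

Let $\Gamma_k\subset\mathcal T_k$ be the translate of the graph $y=y(u)$. The straight-line retraction of $\mathcal T_k$ onto $\Gamma_k$ in the $y$-directions does not increase $h$. So its homotopy operator $H'$ preserves the condition of being supported in $\{h>c\}$.

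Choose a top form of integral $1$, compactly supported in $O_c\cap\{\psi=1\}$, and let $\theta_k$ be its pullback to $\mathcal T_k$. The restriction of $\beta'$ to $\Gamma_k$ is compactly supported over $k+O_c$. The Poincaré lemma with compact supports on $O_c$ therefore gives
$$\beta'=\Big(\int_{\Gamma_k}\beta'\Big)\theta_k+d\gamma+H'd\beta'\quad\text{on }\mathcal T_k,$$
with $\gamma$ supported in $\{h>c\}$. Here $d\beta'=d_W\beta'$, and (8) holds on any fixed compact set.

Extended by zero, $\theta_k$ lies in $\mathcal A$ and satisfies $d_W\theta_k=0$. So $\lambda(\theta_k)=\int_C\theta_k$ by property 2. This number is $1$ if $k=0$ and $m=m^0$, and it is $0$ otherwise. With (8) and (9) we obtain
$$\int_CF_m\,dx=\mathbf 1_{m=m^0}\int_{\Gamma_0}\chi(h)F_{m^0}\,dx+O(e^{N(v-\varepsilon)}).$$
The phase $V+2\pi im^0\cdot x$ has a nondegenerate critical point at $x^0$, with value $\varsigma_0$. By (7), the ordinary saddle-point expansion applies on $\Gamma_0$. This proves (a). ∎

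*Proof of Theorem 2.* Let $f$ be holomorphic near $\Sigma$, and put $e(x)=e^{2\pi i(Nx-\sigma)}$. Let $\gamma_\pm$ be the polygonal path $0\to\pm i\to1\pm i\to1$. The residue theorem gives
$$\frac1N\sum_{\Lambda_\sigma}f=\sum_{|m|\le M}\int_0^1f\,e(x)^m\,dx+\sum_\pm\int_{\gamma_\pm}\frac{f\,e(x)^{\pm(M+1)}}{1-e(x)^{\pm1}}\,dx.\tag{10}$$
The denominators are bounded away from $0$, and $|e(x)^{\pm1}|=e^{-2\pi N|y|}$ on $\gamma_\pm$. Our integrands are $e^{O(N)}$. So, given $\delta>0$, we can fix $M$ such that the parts of $\gamma_\pm$ at distance more than $\delta$ from $\{0,1\}$ contribute $O(1)$.

Consider expressions obtained from $F$ by treating each variable in one of three ways:

- it is *averaged* over its lattice;
- it is *integrated* over $[0,1]$ against a fixed Fourier mode;
- it is *frozen* at a point of $\Sigma$ near $0$ or $1$.

**Claim.** If at least one variable is frozen, there is $\delta>0$ such that the expression is $O(e^{N(v-\delta)})$, uniformly for frozen values within $\delta$ of $\{0,1\}$.

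We induct on twice the number of averaged variables plus the number of integrated ones. If all variables are frozen, the claim holds because $\operatorname{Re}V=0<v$ on $\{0,1\}^n$.

If some variable is averaged, choose $\delta$ that works when this variable is frozen, and apply (10) to it. The finitely many resulting terms are covered by the induction hypothesis.

If no variable is averaged, write $\int_{\delta'}^{1-\delta'}=\int_0^1-\int_0^{\delta'}-\int_{1-\delta'}^1$ in each integrated variable and expand. For small $\delta'$, the induction hypothesis covers every term containing a short interval. It remains to bound the integral over the smaller cube. This is a face integral whose amplitude $a$ absorbs all the dependence on the frozen values. If these are close enough to $\{0,1\}$, that amplitude is $O(e^{N\varepsilon/2})$ on the set $E$ of Proposition 3(b). This proves the claim.

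Apply the same two reductions to $N^{-n}S_N$, always taking $M\ge\max_j|m_j^0|$. Up to an error $O(e^{N(v-\varepsilon)})$, we get a finite sum $\sum_me^{-2\pi im\cdot\sigma}\int_CF_m\,dx$ that includes $m^0$. Proposition 3(a) finishes the proof. ∎

## 4. A state sum for two-bridge links

Let $\mathsf X$ be the one-crossing tangle whose $A$-smoothing is horizontal. Let $R_+$ add a copy of $\mathsf X$ on the right of a tangle, and let $R_-$ add one at the bottom. For signs $\epsilon=(\epsilon_0,\dots,\epsilon_r)$, let $K(\epsilon)$ be the closure of
$$R_{\epsilon_r}^2R_{\epsilon_{r-1}}\cdots R_{\epsilon_0}\mathsf X.$$
We use the numerator closure if $\epsilon_r=+$ and the denominator closure otherwise. The hyperbolic two-bridge links are exactly the links $K(\epsilon)$ with $\epsilon$ nonconstant [GF, Appendix].

### Skein computation

In this section $n=N-1$ and $A=q^{1/4}$. Let $b_h$ be the planar diagram with an $n$-strand Jones–Wenzl idempotent at each corner, $h$ arcs along the top and the bottom, and $n-h$ arcs along each side.

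Yamada's formula [Ya] expands the crossing of two $h$-cables carrying idempotents. The diagram with $l$ arcs along the top and the bottom has coefficient $A^{2l^2-h^2}\binom hl_q$.

The crossing of two $n$-cables is $A^{-n(n-1)}$ times the half twist on $2n$ strands. Pulling the $n-h$ right-hand arcs of $b_h$ through this half twist gives a factor $(-A^{-3})^{n-h}$. It leaves a half twist on $2h$ strands, which is $A^{h(h-1)}$ times the crossing of two $h$-cables. Hence
$$R_+b_h=(-1)^nA^{-n^2-2n}(-A^2)^h\sum_{l\le h}A^{2l^2}\binom hl_qb_l.$$
The numerator closure of $b_h$, divided by the value of the unknot, is $(-1)^h[N]/[N-h]$ in quantum integers. At our root of unity this is $1$ for $h=0$ and $0$ otherwise.

Identify $b_h$ with $(-t)^h$. We suppress scalar factors that are $\doteq i^{eN}$ for a fixed integer $e$; these include the framing corrections. By the $q$-binomial theorem,
$$R_+t^h=q^{h/2}(q^{1/2}t;q)_h.$$
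Reflection in the diagonal gives $R_-=\iota R_+\iota$, where $(\iota p)(t)=t^n\,\overline{p(1/\bar t)}$. Put
$$f_+(t)=\sum_{l=0}^n\frac{q^{-l/2}t^l}{\overline{(q)_l}},\qquad f_-=\iota f_+.$$

Up to the suppressed factors, $\mathsf X=R_+b_n=(q^{1/2}t;q)_n=\sum_hq^{-h/2}t^h$. Also $\sum_{h=0}^n(q)_l\binom hl_q=N$, since the summand is a polynomial in $q^h$ of degree less than $N$ with constant term $1$. These two facts give $R_+\mathsf X=Nf_+$.

At the other end, the closure of $R_+^2t^h$ is $q^{h/2}(q)_h=Nq^{h/2}/\overline{(q)_{n-h}}$. Combining these formulas with their reflections, we get
$$J_N(K(\epsilon))\doteq i^{eN}N^2\,[t^n]\big(f_{\epsilon_r}\cdot R_{\epsilon_{r-1}}\cdots R_{\epsilon_1}f_{\epsilon_0}\big),\tag{11}$$
where $[t^n]$ extracts the coefficient of $t^n$.

### Passing to quantum dilogarithms

Put $\Phi_+=\Phi$ and $\Phi_-=e^{\pi iN(x^2-x+1/6)}\Phi$. Their phases are $\mathcal L_\pm(x)=\pm\operatorname{Li}_2(z^{\pm1})/2\pi i$. The next lemma is a form of the Fourier transform of the cyclic dilogarithm (compare [FK]).

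**Lemma 4.** *Let $\{\sigma,\sigma'\}=\{\frac13,\frac23\}$. There are constants $c_N^\pm\doteq N^{-1/2}e^{\pm\pi iN/12}$ such that, for $x\in\Lambda_\sigma$ and $\deg p\le n$,*
$$(R_\pm p)(e^{2\pi ix})=c_N^\pm\sum_{x'\in\Lambda_{\sigma'}}e^{\pm2\pi iNxx'+\pi i(x'-x)}\,\Phi_\pm(x)\Phi_\pm(x')\,p(e^{2\pi ix'}).$$

*Proof.* By (1), $(q^{1/2}e^{2\pi ix};q)_h=\Phi(x)/\Phi(x+h/N)$. So finite Fourier inversion gives $R_+$ the kernel $N^{-1}\Phi(x)e^{2\pi iNxx'-\pi ix}g(x')$, where
$$g(x')=\sum_{w\in\Lambda_\sigma}\Phi(w)^{-1}e^{\pi iw-2\pi iNx'w},\qquad x'\in(\mathbb Z+\sigma')/N.$$
Here we used that the summand has period $1$ in $w$. This follows from (1) and $1+e^{2\pi i\sigma}+e^{2\pi i\sigma'}=0$.

Shifting $w$ by $1/N$ gives $q\,g(x'-1/N)=(q^{1/2}-e^{2\pi ix'})g(x')$. The function $e^{\pi ix'}\Phi(x')$ satisfies the same recurrence. Hence $g(x')=C_Ne^{\pi ix'}\Phi(x')$ for a constant $C_N$.

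To find $C_N$, take $x'=\frac16+\frac\theta N$ with $\theta$ bounded. The phase of the sum is $-\mathcal L(w)-\pi iw/3$. Its real part has a unique maximum on $[0,1]$, at $w=\frac56$, and this is a nondegenerate critical point of the phase. Laplace's method for sums, with $\mathcal L(\frac16)+\mathcal L(\frac56)=-\pi i/36$, gives
$$C_N\sim N^{1/2}e^{-\pi iN/4-2\pi i\theta}\sum_{k\ge0}P_k(\theta)N^{-k},$$
where the $P_k$ are polynomials and $P_0$ is a nonzero constant. When $6\mid N$, every $\theta\in\sigma'+\mathbb Z$ is allowed, so all the $P_k$ are constant. In general $\theta\equiv\sigma'-N/6\pmod 1$, and therefore $C_N\doteq N^{1/2}e^{\pi iN/12}$.

The formula for $R_-$ follows by conjugation, using (2). ∎

Let $r\ge2$. For $1\le j\le r$, let $\sigma_j$ alternate between $\frac13$ and $\frac23$, and let $\sigma_0=\sigma_{r+1}=\frac12$. By (2) and (3), for $x\in\Lambda_\sigma$,
$$f_\pm(e^{2\pi ix})\doteq N^{-1/2}e^{\mp\pi iN/12}\sum_{x'\in\Lambda_{1/2}}\Phi_\mp(x')\,e^{\pm2\pi iNxx'-\pi i(x\pm x')},$$
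with an implied factor independent of $x$. The coefficient in (11) is the average over $\Lambda_{\sigma_r}$ of $t^{-n}$ times the polynomial. Therefore
$$J_N(K(\epsilon))\doteq i^{eN}N^{(1-r)/2}S_N.\tag{12}$$
Here $S_N$ is a sum as in Section 3 in the variables $x_0,\dots,x_{r+1}$, with $d=(1,1,2,\dots,2,1,1)$. Its amplitude is the exponential of a linear form, and its potential is
$$\begin{aligned}V={}&2\pi i\sum_{j=0}^r\epsilon_jx_jx_{j+1}+\mathcal L_{-\epsilon_0}(x_0)+\mathcal L_{-\epsilon_r}(x_{r+1})-\frac{\pi i}{12}(\epsilon_0+\epsilon_r)\\&+\sum_{j=1}^{r-1}\Big(\mathcal L_{\epsilon_j}(x_j)+\mathcal L_{\epsilon_j}(x_{j+1})+\frac{\pi i}{12}\epsilon_j\Big).\end{aligned}\tag{13}$$

## 5. Verification of (H)

For any signs $\epsilon=(\epsilon_0,\dots,\epsilon_r)$ with $r\geq1$, consider the equations
$$z_{j-1}^{\epsilon_{j-1}}z_{j+1}^{\epsilon_j}=(1-z_j^{\epsilon_{j-1}})(1-z_j^{\epsilon_j})\quad(1\le j\le r),\qquad z_0=z_{r+1}=1,\tag{14}$$
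in unknowns $z_1,\dots,z_r\in\mathbb C\setminus\{0,1\}$. The *volume* of a solution is $2\sum_j D(z_j)$. Put $\mathsf v(\epsilon)=\operatorname{Vol}(K(\epsilon))$ if $\epsilon$ is nonconstant, and $\mathsf v(\epsilon)=0$ otherwise. Write $z^{(+)}=1/(1-z)$ and $z^{(-)}=1-1/z$.

**Lemma 5.** *If $\epsilon$ is constant, every solution has volume $0$. Otherwise there is a solution of volume $\mathsf v(\epsilon)$ with $\operatorname{Im}z_j>0$ for $1\le j\le r$, called geometric, and every other solution has smaller volume.*

*Proof.* Suppose all signs are $+$. Define $U_0=1$, $U_1^2=z_1$ and $U_{j+1}=U_1U_j-U_{j-1}$. Then $U_{j-1}U_{j+1}=U_j^2-1$, so $z_j=U_j^2$. The condition $z_{r+1}=1$ gives $U_rU_{r+2}=0$. Chebyshev polynomials have real zeros, so all the $z_j$ are real. If all signs are $-$, invert the $z_j$.

For nonconstant $\epsilon$ we use the Sakuma–Weeks triangulation [SW], as described in [GF, Appendix]. It contains four-punctured spheres $S_0,\dots,S_r$, and $S_j$ has three pairs of edges $\alpha_j,\beta_j,\gamma_j$. Between $S_{j-1}$ and $S_j$ lies layer $j$, made of two tetrahedra that exchange the diagonals $\beta_{j-1}$ for $\alpha_j$.

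The other two pairs of edges of a layer belong to both tetrahedra; call them its sides of type $+$ and $-$. A tetrahedron with shape $z$ at its diagonals has shape $z^{(\pm)}$ at its sides of type $\pm$. The pair $\beta_j$ has type $\epsilon_j$ in layer $j$, the pair $\alpha_j$ has type $\epsilon_j$ in layer $j+1$, and $\gamma_j$ has type $-\epsilon_j$ in both.

The sphere $S_0$ is folded along $\alpha_0$, which identifies its other four edges. Likewise $S_r$ is folded along $\beta_r$. By [GF], the triangulation is geometric, and the two tetrahedra in each layer have the same shape.

Give both tetrahedra of layer $j$ the shape $z_j$. Give $\alpha_j,\beta_j,\gamma_j$ the weights
$$z_j,\qquad 1/z_{j+1},\qquad -z_{j+1}/z_j.$$
Since $zz^{(+)}z^{(-)}=-1$, equation $j$ of (14) is equivalent to this rule: *from $S_{j-1}$ to $S_j$, the weight of a side of type $\pm$ is multiplied by $(z_j^{(\pm)})^2$.*

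In the complete structure, consider the product of the shapes at an edge of $S_j$ on the side of layer $j$. It is $z_j$ at $\alpha_j$ and $1/z_{j+1}$ at $\beta_j$. The three such products at a puncture multiply to $-1$, because the meridian is parabolic. So these products are the weights, and the rule holds. This gives the geometric solution.

Conversely, take any solution of (14). By the rule, the product of the shapes around an edge telescopes, leaving only weights on $S_0$ and $S_r$. The fold edges have weight $1$, and the weights of the four edges identified by either fold have product $1$. So Thurston's edge equations hold.

The associated representation has volume $2\sum D(z_j)$. By volume rigidity [Fr], this is at most $\operatorname{Vol}(K(\epsilon))$, with equality only for the holonomy of the complete structure. In that case the ideal vertices must be the parabolic fixed points, which determines the shapes. ∎

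For an interval of integers $I=[a,b]\subset[1,r]$, put $\epsilon_I=(\epsilon_{a-1},\dots,\epsilon_b)$.

**Lemma 6.** *Let $\epsilon$ be nonconstant. Let $\mathcal I$ be a family of disjoint, pairwise nonadjacent intervals whose union is not $[1,r]$. Then $\sum_{I\in\mathcal I}\mathsf v(\epsilon_I)<\mathsf v(\epsilon)$.*

*Proof.* Consider the convex set of nonnegative angles $(\theta_j,\phi_j^+,\phi_j^-)_{1\le j\le r}$ satisfying $\theta_j+\phi_j^++\phi_j^-=\pi$ and
$$\epsilon_{j-1}(\theta_{j-1}+\phi_j^{\epsilon_{j-1}}-\pi)+\epsilon_j(\theta_{j+1}+\phi_j^{\epsilon_j}-\pi)=0,\tag{15}$$
where $\theta_0=\theta_{r+1}=0$. Let $\mathcal V$ be twice the total volume of the ideal tetrahedra with these angles. It is continuous, and strictly concave where all the angles are positive.

The arguments of $(z_j,z_j^{(+)},z_j^{(-)})$ at the geometric solution satisfy (15), since the left side is a multiple of $2\pi$ lying in $(-2\pi,2\pi)$. For either sign,
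$$dD(z)=\mp\log|z|\,d\phi^\pm-\log|1-z^{\pm1}|\,d\theta.$$
Use this once with the sign $\epsilon_{j-1}$ and once with $\epsilon_j$. With (15) it gives
$$d\mathcal V=\sum_j\log\left|\frac{z_{j-1}^{\epsilon_{j-1}}z_{j+1}^{\epsilon_j}}{(1-z_j^{\epsilon_{j-1}})(1-z_j^{\epsilon_j})}\right|d\theta_j,$$
which vanishes at the geometric solution. So that solution is the unique maximum of $\mathcal V$.

Discard the intervals with $\epsilon_I$ constant. On each remaining interval, take the angles of the geometric solution for $\epsilon_I$. At every other index put $\theta_j=0$ and solve (15) for $\phi_j^\pm$. These are nonnegative because $\theta_{j\pm1}\in[0,\pi]$. We obtain a different point of the convex set, at which $\mathcal V=\sum\mathsf v(\epsilon_I)$. ∎

Now let $\epsilon$ be nonconstant with $r\geq2$, and return to (13). Write $w=e^{2\pi ix_0}$ and $w'=e^{2\pi ix_{r+1}}$, keeping the convention $z_0=z_{r+1}=1$. For $1<j<r$, the function $G_j$ is the left side of (14) divided by the right side. Also
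$$G_0=\frac{z_1^{\epsilon_0}}{1-w^{-\epsilon_0}},\qquad G_1=\frac{w^{\epsilon_0}z_2^{\epsilon_1}}{1-z_1^{\epsilon_1}},$$
with symmetric formulas at the other end, and
$$2\pi\mathcal D=D(w)+D(w')+\sum_{j=1}^{r-1}\big(D(z_j)+D(z_{j+1})\big).$$
Thus the equations $G_j=1$ amount to (14) together with $w=z_1^{(\epsilon_0)}$ and $w'=z_r^{(\epsilon_r)}$. The geometric solution gives a point $z^0$ with all coordinates in the upper half-plane, and $2\pi\mathcal D(z^0)=\mathsf v(\epsilon)$.

**Proposition 7.** *The point $z^0$ satisfies (H).*

*Proof.* Take a sequence as in (H). It suffices to treat subsequences on which every coordinate converges in $\mathbb{CP}^1$. Call a coordinate *degenerate* if its limit is $0$, $1$ or $\infty$; then its $D$-value tends to $0$. Whenever the limit of a coordinate is not $1$, the corresponding $G_j$ tends to $1$.

If no coordinate is degenerate, the limit is $z^0$ by Lemma 5. Assume that some coordinate is degenerate. We show that $\lim2\pi\mathcal D<\mathsf v(\epsilon)$, a contradiction.

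*The ends.* If $w$ is nondegenerate, then $G_0\to1$, so $z_1$ is nondegenerate. Suppose that $z_1$ is nondegenerate and $w$ is degenerate. Then $G_0\not\to1$, so $w\to1$. The equations for $G_1,G_2,\dots$ now give successively $z_j^{\epsilon_j}+z_{j+1}^{\epsilon_j}\to1$ for $1\le j<r$, and finally $w'\to1$. Since $D(1-z)=-D(z)$, we get $\mathcal D\to0$, as required.

We may therefore assume that $w,z_1$ are both degenerate or both nondegenerate, and likewise for $w',z_r$. Then $\lim2\pi\mathcal D=\lim2\sum_{j=1}^rD(z_j)$. Moreover, at each nondegenerate index the ratio of the two sides of (14) tends to $1$.

*Runs.* Consider a maximal interval $I$ of nondegenerate indices. Call it *ordinary* if both neighbouring $z$'s tend to $1$. Its limit then solves (14) for $\epsilon_I$, so it contributes at most $\mathsf v(\epsilon_I)$.

If $I$ is not ordinary, (14) forces $I=\{a\}$, with one of $z_{a-1}^{\epsilon_{a-1}}$ and $z_{a+1}^{\epsilon_a}$ tending to $0$ and the other to $\infty$. Call such an index $a$ *exceptional*. Let $a^*\in\{a-1,a+1\}$ be the neighbour whose term tends to $0$.

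*Exceptional indices.* The equations are invariant under reversing the indices, and under changing all signs while inverting all coordinates. So to analyse $a$ we may assume that $a^*=a+1$, $\epsilon_a=+$ and $z_{a+1}\to0$. Then $G_{a+1}\to1$. If $a+1=r$, this makes $w'$ nondegenerate while $z_r$ is degenerate, which we have excluded. So $a+1<r$, and there are two cases.

1. **$\epsilon_{a+1}=+$.** Then $z_az_{a+2}\to1$. Hence $a+2$ is exceptional with $(a+2)^*=a+1$. The contributions of $a$ and $a+2$ cancel, since $D(1/z)=-D(z)$.

2. **$\epsilon_{a+1}=-$.** Then $z_{a+2}/z_{a+1}\to-\lim z_a$, so $z_{a+2}\to0$. Suppose that $a+3$ is exceptional with $(a+3)^*=a+2$. Then $\epsilon_{a+2}=+$, and symmetrically $z_{a+1}/z_{a+2}\to-\lim z_{a+3}$. Thus $z_az_{a+3}\to1$, and the contributions of $a$ and $a+3$ cancel.

The cancelling pairs are disjoint, because each exceptional $a$ can be paired only in the direction of $a^*$.

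Every unpaired exceptional index falls under case 2, so $\epsilon_{\{a^*\}}$ consists of two opposite signs. It describes the figure-eight knot, whose volume is $2\max D$. Hence $a$ contributes at most $\mathsf v(\epsilon_{\{a^*\}})$.

Let $\mathcal I$ consist of the ordinary intervals and the singletons $\{a^*\}$ for unpaired exceptional $a$. In the notation of case 2, the neighbours of $a^*$ are $a$ and $a+2$. The index $a$ is exceptional, so it lies in no member of $\mathcal I$. The index $a+2$ is degenerate, so it could lie in a member only as $(a+3)^*$, and then $a$ would be paired.

Thus the members of $\mathcal I$ are disjoint and nonadjacent. Their union omits every exceptional index, and if there is none, it omits every degenerate index. Lemma 6 gives $\lim2\pi\mathcal D\le\sum_{\mathcal I}\mathsf v(\epsilon_I)<\mathsf v(\epsilon)$. ∎

**Proof of the first assertion of Theorem 1.** For $r\ge2$, Theorem 2 applies to (12), which has $r+2$ variables. It gives $J_N\doteq N^{3/2}e^{N\varsigma}$ with
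$$\varsigma=V(x^0)-x^0\cdot\nabla V(x^0)+\tfrac{\pi i}{2}e,\qquad 2\pi\operatorname{Re}\varsigma=\operatorname{Vol}(K),\tag{16}$$
where $e$ is the integer in (12). For $r=1$, the link is the figure-eight knot, for which all of Theorem 1 is known [AH]. It also follows from (11), which reads $J_N\doteq i^{eN}N\sum_{\Lambda_{1/2}}\Phi_+\Phi_-$, by Theorem 2 with $z^0=e^{\pi i/3}$. ∎

## 6. The Chern–Simons invariant

Let $K(\epsilon)$ be a hyperbolic knot with $r\ge2$. Put $\operatorname{li}=\operatorname{Li}_2-\pi^2/6$. Yokota's potential of its standard open alternating diagram (see [OT, GY]) is $Y=\sum_{j=0}^r\epsilon_jY_j$, where
$$Y_0=-\operatorname{li}(1/\eta_1),\qquad Y_r=-\operatorname{li}(\eta_r),$$
$$Y_j=\operatorname{li}(\eta_j/\eta_{j+1})-\operatorname{li}(\eta_j)-\operatorname{li}(1/\eta_{j+1})\qquad(0<j<r).$$
For a function $f$ of logarithmic variables $l_k$, write $f^\flat=f-\sum_k l_k\,\partial f/\partial l_k$.

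We use Yokota's theorem [Yo] in the form given in [Ch, CM]. Suppose that $\exp(\eta_j\partial Y/\partial\eta_j)=1$ for all $j$, and that no argument of $\operatorname{li}$ is $0$, $1$ or $\infty$. Then $\eta$ determines a parabolic representation $\varrho$ with
$$Y^\flat(\eta)\equiv i\big(\operatorname{vol}(\varrho)+i\operatorname{cs}(\varrho)\big)\pmod{\pi^2}.\tag{17}$$
The left side is independent of the branches modulo $4\pi^2$.

At our geometric solution put
$$\eta_j=\frac{z_{j-1}^{\epsilon_{j-1}}}{1-z_j^{\epsilon_{j-1}}}=\frac{1-z_j^{\epsilon_j}}{z_{j+1}^{\epsilon_j}}.$$
In particular $\eta_1=w^{\epsilon_0}$ and $\eta_r=(w')^{-\epsilon_r}$. By (13), $2\pi iV=\sum_{j=0}^r\epsilon_jE_j$, with $E_j$ as follows.

For $0<j<r$, put $\log s=2\pi i\epsilon_jx_j$ and $\log t=2\pi i\epsilon_jx_{j+1}$. Then
$$E_j=\operatorname{Li}_2(s)+\operatorname{Li}_2(t)+\log s\log t-\pi^2/6,$$
and $\eta_j=(1-s)/t$, $\eta_{j+1}=s/(1-t)$. For $0<s,t<1$ with $s+t>1$, Abel's five-term identity and Euler's reflection formula give
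$$Y_j=\tfrac{\pi^2}6-\operatorname{Li}_2(1-s)-\operatorname{Li}_2(1-t)-\log s\log t=E_j^\flat.$$
Differentiation gives $\eta_j\partial_{\eta_j}Y_j=\log s$ and $\eta_{j+1}\partial_{\eta_{j+1}}Y_j=-\log t$.

Continue these identities to the region where $\operatorname{Im}s$ and $\operatorname{Im}t$ both have sign $\epsilon_j$. There $s+t\ne1$, so no argument of $\operatorname{li}$ is $0$, $1$ or $\infty$. The identities therefore hold at the geometric solution, for a suitable branch of $Y_j$.

At the first end, $E_0=-\operatorname{li}(w^{-\epsilon_0})+(2\pi i)^2x_0x_1$. Since $G_0=1$, the number $\partial_0E_0(x^0)$ lies in $(2\pi i)^2\mathbb Z$. So $-\operatorname{li}(w^{-\epsilon_0})-x_0\,\partial_0E_0(x^0)$ is a branch of $Y_0$. At the geometric solution this branch satisfies $Y_0=E_0^\flat$ and $\epsilon_0\eta_1\partial_{\eta_1}Y_0=-2\pi ix_1$. The other end is symmetric.

On these branches $\eta_j\partial_{\eta_j}Y=2\pi ix_j-2\pi ix_j=0$ for every $j$. Hence, by (16),
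$$Y^\flat(\eta)=Y(\eta)=2\pi iV^\flat(x^0)\equiv2\pi i\varsigma\pmod{\pi^2}.$$
Taking imaginary parts in (17) gives $\operatorname{vol}(\varrho)=\operatorname{Vol}(K)$. By [Fr], $\varrho$ is the holonomy of the complete structure. So (17) says that $2\pi\varsigma\equiv\operatorname{Vol}(K)+i\operatorname{CS}(K)\pmod{i\pi^2}$. This completes the proof of Theorem 1. ∎

## References

- [AH] J. E. Andersen, S. K. Hansen, *Asymptotics of the quantum invariants for surgeries on the figure 8 knot*, J. Knot Theory Ramifications 15 (2006).
- [BGP] F. Ben Aribi, F. Guéritaud, E. Piguet-Nakazawa, *Geometric triangulations and the Teichmüller TQFT volume conjecture for twist knots*, Quantum Topol. 14 (2023).
- [Ch] J. Cho, *Yokota theory, the invariant trace fields of hyperbolic knots and the Borel regulator map*, arXiv:1005.3094.
- [CM] J. Cho, J. Murakami, *Optimistic limits of the colored Jones polynomials*, arXiv:1009.3137.
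- [CZ] Q. Chen, S. Zhu, *On the asymptotic expansions of various quantum invariants II*, arXiv:2307.13670.
- [FK] L. Faddeev, R. Kashaev, *Quantum dilogarithm*, Modern Phys. Lett. A 9 (1994).
- [Fr] S. Francaviglia, *Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds*, Int. Math. Res. Not. 2004.
- [FW] V. Fantini, C. Wheeler, *Summability for state integrals of hyperbolic knots*, preprint (2024).
- [GF] F. Guéritaud, with an appendix by D. Futer, *On canonical triangulations of once-punctured torus bundles and two-bridge link complements*, Geom. Topol. 10 (2006).
- [GY] S. Garoufalidis, S. Yoon, *1-loop equals torsion for two-bridge knots*, arXiv:2411.03801.
- [Ka] R. Kashaev, *The hyperbolic volume of knots from the quantum dilogarithm*, Lett. Math. Phys. 39 (1997).
- [KT] R. Kashaev, O. Tirkkonen, *A proof of the volume conjecture on torus knots*, Zap. Nauchn. Sem. POMI 269 (2000).
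- [MM] H. Murakami, J. Murakami, *The colored Jones polynomials and the simplicial volume of a knot*, Acta Math. 186 (2001).
- [MMOTY] H. Murakami, J. Murakami, M. Okamoto, T. Takata, Y. Yokota, *Kashaev's conjecture and the Chern–Simons invariants of knots and links*, Experiment. Math. 11 (2002).
- [Mu] J. Murakami, *Complexified tetrahedrons, fundamental groups, and volume conjecture for double twist knots*, arXiv:2501.00225.
- [MWYY] Y. Meng, B. Wu, T. Yang, Y. Yang, *On the Volume Conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume*, arXiv:2611.08517.
- [O1] T. Ohtsuki, *On the asymptotic expansion of the Kashaev invariant of the $5_2$ knot*, Quantum Topol. 7 (2016).
- [O2] T. Ohtsuki, *On the asymptotic expansions of the Kashaev invariant of hyperbolic knots with seven crossings*, Internat. J. Math. 28 (2017).
- [OT] T. Ohtsuki, T. Takata, *On the Kashaev invariant and the twisted Reidemeister torsion of two-bridge knots*, Geom. Topol. 19 (2015).
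- [OY] T. Ohtsuki, Y. Yokota, *On the asymptotic expansions of the Kashaev invariant of the knots with 6 crossings*, Math. Proc. Cambridge Philos. Soc. 165 (2018).
- [Sh] C. Shen, *The Chen–Yang volume conjecture for long integral fillings of fundamental shadow links*, arXiv:2609.11839.
- [SW] M. Sakuma, J. Weeks, *Examples of canonical decompositions of hyperbolic link complements*, Japan. J. Math. 21 (1995).
- [Ve] R. van der Veen, *Proof of the volume conjecture for Whitehead chains*, Acta Math. Vietnam. 33 (2008).
- [Wi] E. Witten, *Analytic continuation of Chern–Simons theory*, AMS/IP Stud. Adv. Math. 50 (2011).
- [Ya] S. Yamada, *A topological invariant of spatial regular graphs*, in Knots 90, de Gruyter (1992).
- [Yo] Y. Yokota, *On the complex volume of hyperbolic knots*, J. Knot Theory Ramifications 20 (2011).
- [Zh] H. Zheng, *Proof of the volume conjecture for Whitehead doubles of a family of torus knots*, Chinese Ann. Math. Ser. B 28 (2007).
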